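# Phonon spectrum and Wu's correction for Bose gases with scattering length $N^{\kappa-1}$, $\kappa<1/3$

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $V\in L^1(\mathbb R^3)$ be nonnegative, radial and compactly supported, with scattering length $\mathfrak a>0$. For $N$ bosons on the unit torus, consider the operator defined by the quadratic form of
$$H=\sum_{i=1}^N-\Delta_i+\sum_{i<j}N^{2-2\kappa}V\big(N^{1-\kappa}(x_i-x_j)\big).$$
Let $E_N$ be its ground state energy, and let $0=\lambda_0\le\lambda_1\le\dots$ be the eigenvalues of $H-E_N$. Momenta range over $2\pi\mathbb Z^3$. Let $0=\nu_0\le\nu_1\le\dots$ list, with multiplicity, the finite sums $\sum_{p\ne0}n_p\sqrt{p^4+16\pi\mathfrak aN^\kappa p^2}$ with $n_p\in\mathbb N_0$. Put
$$E^{\rm Bog}=4\pi\mathfrak aN^\kappa(N-1)+e_\Lambda\mathfrak a^2N^{2\kappa}+\frac12\sum_{p\ne0}\Big[\sqrt{p^4+16\pi\mathfrak aN^\kappa p^2}-p^2-8\pi\mathfrak aN^\kappa+\frac{(8\pi\mathfrak aN^\kappa)^2}{2p^2}\Big].$$
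Here $e_\Lambda=16\pi^2\lim_{x\to0}\big(\frac1{4\pi|x|}-\sum_{p\neq0}p^{-2}e^{ipx}\big)$ is the constant of [1, 2], written through the Green function of the torus. (The two definitions agree, since for small $\kappa>0$ both [2] and Theorem 1 below apply.)

### Previous results

- For $\kappa=0$, Boccato, Brennecke, Cenatiempo and Schlein [1] proved $E_N=E^{\rm Bog}+o(1)$ and $\lambda_j=\nu_j+o(1)$.
- Brennecke, Caporaletti and Schlein [2] extended this to very small $\kappa>0$, for $V\in L^3$ and eigenvalues below $N^{\kappa/2+\mu}$ with small $\mu$.
- The largest range I know of is due to Brooks [3]: $\kappa<1/8$, for radially decreasing $V\in L^1$ and each fixed $j$, with error $O(N^{-5/16+5\kappa/2})$.
- The logarithmic correction predicted by Wu [4] was proved for $\kappa=0$ by Caraci, Olgiati, Saint Aubin and Schlein [5]. Brooks, Oldenburg, Saint Aubin and Schlein [6] obtained it as an upper bound in the thermodynamic limit. I know of no matching lower bound for any $\kappa>0$.

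Condensation is known in larger boxes [7, 8], and has recently been announced in the thermodynamic limit [9]. These results are not used here.

### New results

**Theorem 1.** *Let $0<\kappa<1/3$ and $\alpha_\kappa=\min\{\frac{1-3\kappa}2,\frac{2-5\kappa}6\}$.*

*(a) As $N\to\infty$,*
$$E_N=E^{\rm Bog}-64\pi\Big(\frac{4\pi}3-\sqrt3\Big)\Big(1-\frac{3\kappa}2\Big)\mathfrak a^4N^{4\kappa-1}\log N+O\big(N^{4\kappa-1}\sqrt{\log N}\big).$$

*(b) For every $\alpha<\alpha_\kappa$ there are $c,C>0$ such that, for large $N$,*
$$|\lambda_j-\nu_j|\le CN^{-\alpha}\nu_j\qquad\text{whenever }\min\{\lambda_j,\nu_j\}\le cN^\kappa .$$

**Corollary.** *For $0<\kappa<1/4$ and $\mu<\min\{\kappa/2,(1-4\kappa)/3\}$, the main theorem of [2] holds: for some $\varepsilon>0$, $E_N=E^{\rm Bog}+O(N^{-\varepsilon})$, and $\lambda_j=\nu_j+O(N^{-\varepsilon})$ below $N^{\kappa/2+\mu}$. The threshold is sharp: for $1/4\le\kappa<1/3$, $E_N-E^{\rm Bog}\to-\infty$.*

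Thus the range for the spectrum grows from $1/8$ to $1/3$, without monotonicity of $V$, and the energy window grows to order $N^\kappa$. For $\kappa\ge1/4$ the spectral error is only shown to be small relative to $\nu_j$. Hard cores and $\kappa\geq 1/3$ are not treated.

### Method

For $\kappa>2/7$, the error in (a) exceeds the gap $N^{\kappa/2}$, so comparing total energies cannot give (b). We instead construct approximate lowering operators (§8) and prove that they determine $e^{-t(H-E_N)}$ in operator norm (§9).

Several ingredients come from earlier work. The completion of squares follows Brooks [3], in the spirit of Fournais and Solovej [10]. The cubic kernel of the trial state is modelled on [5]. The excitation space and its localization follow [11]. Lemma 2 uses Neumann bracketing as in [12, 13, 8] and the reflection method of [14].

### Notation

Constants may depend on $V$, $\kappa$ and a small fixed $\varepsilon\in(0,\alpha_\kappa)$, and $N$ is large. *Negligible* means $O(N^{-j})$ for every $j$. Set
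$$\ell=N^{\kappa-1},\quad v=\ell^{-2}V(\cdot/\ell),\quad g=8\pi\mathfrak a\ell,\quad M=\sqrt{Ng},\quad L=\log N,$$
$$\eta=\frac{M^3}{\sqrt N},\qquad \mathfrak e=\ell M^6,\qquad \bar n=N^\varepsilon\max\{M^3,(NM)^{1/3}\},\qquad \zeta^2=\frac{M^3\bar n}N .$$
We constantly use
$$\|v\|_1\asymp\ell\asymp M^2/N,\qquad \mathfrak e\asymp M^2\eta^2\asymp N^{4\kappa-1},\qquad \eta\le\zeta\asymp N^{\varepsilon/2-\alpha_\kappa}.$$

A momentum is *low* if $0<|p|\le M$, *high* if $|p|>M$, and *hard* if $|p|>M/20$. Write $a_x=\sum e^{ipx}a_p$, $n_p=a_p^*a_p$, $\mathcal N=\sum_{p\ne0}n_p$ and $\mathcal N_h=\sum_{\rm hard}n_p$. The symbol $O^\#$ means $O$ or $O^*$. For $j=1,2$ let
$$\mathcal W_j=\sum_p\min\{|p|/M,1\}^j\,n_p,\qquad \mathcal X_j=\operatorname{Ran}1(\mathcal W_j\le\bar n).$$
Then $\mathcal X_1\subset\mathcal X_2$. On $\mathcal X_j$ we have $\mathcal N\le M^j\bar n\le\zeta^2N$ and $\mathcal N_h\lesssim\bar n$.

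Unless stated otherwise, $\Psi$ is a unit vector in the form domain, and an operator in an estimate stands for its expectation $\langle\cdot\rangle$ in $\Psi$.

## 2. An identity and an a priori bound

Let $P(x,y)$ and $\Theta(x,y)$ be symmetric in $x,y$ and linear in products of two annihilation operators. Put $T=-\Delta_x-\Delta_y$ and
$$c_x=a_x+\int a_y^*\Theta(x,y)\,dy,\qquad \psi_{xy}=a_xa_y-P(x,y)+\Theta(x,y).$$
Expanding the squares and using the commutation relations gives, on the torus or in a Neumann cube,
$$\langle H\rangle=\int\|\nabla c_x\Psi\|^2+\mathcal V+\mathcal I-\mathcal R,\qquad \mathcal V=\tfrac12\iint v\,\|\psi_{xy}\Psi\|^2, \tag{2.1}$$
where
$$\mathcal I=\operatorname{Re}\iint\langle a_xa_y\Psi,[v(P-\Theta)-T\Theta]\Psi\rangle-\tfrac12\iint\big(\|\nabla\Theta\Psi\|^2+v\|(P-\Theta)\Psi\|^2\big),$$
$$\mathcal R=\iiint\langle a_z\nabla_x\Theta(x,y)\Psi,\;a_y\nabla_x\Theta(x,z)\Psi\rangle .$$

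**Lemma 2.** $H\ge\frac12gN^2+cM^2\mathcal W_2-CM^5L$.

*Proof. Step 1.* Consider the Hamiltonian $H_n$ of $n$ bosons in the unit Neumann cube $B$ with potential $v_s=s^{-2}V(\cdot/s)$, where $s\asymp\ell M$. Let $n_+=n-n_0$. We claim that, for a small $c_0$ depending only on $V$,
$$H_n\ge4\pi\mathfrak asn^2+n_+-CL\qquad\text{if }ns\le c_0. \tag{2.2}$$

Let $\omega=(T+1+v_s)^{-1}v_s$, so that $0\le\omega\le1$. As an integral operator,
$$\omega=\int_0^\infty e^{-tK}[v_s(1-\omega)]e^{-tK}dt,\qquad K=-\Delta+\tfrac12.$$
The bracket has operator norm $O(s)$. Since $\|e^{-tK}\|_{\rm HS}\lesssim1+t^{-3/4}$ and $\|\nabla e^{-tK}\|\lesssim t^{-1/2}$, we get $\|\omega\|_2+\|\nabla_x\omega\|_{\rm op}\lesssim s$.

On $\mathbb R^3$ solve $(-2\Delta+1)\omega^0=\nu:=v_s(1-\omega^0)$. Then $0\le\omega^0\lesssim se^{-|x|/2}/(s+|x|)$. The variational principle for $\mathfrak a$ gives $\int\omega^0=\int\nu\ge8\pi\mathfrak as$.

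Put $\tilde\omega(x,y)=\sum_\tau\omega^0(x-\tau y)$, summed over the group generated by reflections in the faces of $B$. Then
$$(T+1+v_s)(\tilde\omega-\omega)=e:=\sum_{\tau\ne1}\big[\nu(x-\tau y)+v_s(x-y)\omega^0(x-\tau y)\big]\ge0,$$
and $\int e\,dy\lesssim s^2/(s+\operatorname{dist}(x,\partial B))$. Hence
$$d(x):=\int(\tilde\omega-\omega)\,dy=\int\omega^0-\int\omega(x,y)\,dy$$
is nonnegative and satisfies $(1-\Delta)d\le\int e\,dy$. Testing with $1$ and with $d$ gives $\|d\|_1\lesssim s^2L$ and $\|d\|_{H^1}^2\lesssim s^3L$.

Use (2.1) with $P=a_0^2$ and $\Theta=\omega a_0^2$. We have $v_s(1-\omega)-T\omega=\omega$ and $\iint(|\nabla\omega|^2+v_s(1-\omega)^2)\le\iint\omega$. Separating the constant mode, and using the Poincaré inequality in the first line, we find
$$\int\|\nabla c_x\Psi\|^2\ge4n_+-Cn^2s^2(n_++1)-Cn^3\|d\|_2^2,$$
$$\mathcal R\lesssim n^2s^2n_++n^3\|\nabla d\|_2^2,$$
$$\mathcal I\ge\tfrac12(8\pi\mathfrak as-\|d\|_1)\,n_0(n_0-1)-Cns(n_++1)-Cn^{3/2}\|d\|_2\langle n_+\rangle^{1/2}.$$
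These imply (2.2).

*Step 2.* Divide the torus into cubes of side $b\asymp1/M$, and put $s=\ell/b$. Take $bM$ so small that $\rho=Nb^3$ satisfies $4\rho\le n_*:=\lfloor c_0/s\rfloor$. By (2.2),
$$H_n-n_+-8\pi\mathfrak as\rho n\ge-4\pi\mathfrak as\rho^2-CL\qquad(n\le n_*),$$
and the left side is nonnegative for $n=n_*$. Split the particles into groups of size $n_*$ and a remainder, and drop the interaction between groups. This extends the bound to all $n$.

Neumann bracketing now gives $H\ge\frac12gN^2+b^{-2}\sum_{\rm cubes}n_+-CM^5L$. Averaging over translations of the grid turns $\sum n_+$ into
$$\sum_p\Big(1-\prod_{i=1}^3\operatorname{sinc}^2(bp_i/2)\Big)n_p\gtrsim\mathcal W_2.\qquad\square$$

## 3. Scattering data and quasi-particles

Let $\mathcal L$ be the set of pairs $(p,q)$ such that $p=0$, or $q=0$, or both are low. On the support of $v(x-y)$ let $e_k=e^{ik(x+y)/2}$, using the midpoint of the short segment from $x$ to $y$. For $|k|\le1/\ell$, let
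$$\omega_k(x,y)=\sum_{p+q=k,\ (p,q)\notin\mathcal L}\omega_{pq}e^{ipx+iqy}$$
minimize $\iint(|\nabla\omega_k|^2+v|e_k-\omega_k|^2)$, and call the minimum $g_k$. Let $t_{pq}$, for $p+q=k$, be the Fourier coefficients of $v(e_k-\omega_k)$. Set $\omega_{pq}=0$ on $\mathcal L$, and $\omega_{pq}=t_{pq}=0$ if $|p+q|>1/\ell$.

**Lemma 3.** *The coefficients are real, symmetric and even. Off $\mathcal L$, $\omega_{pq}=t_{pq}/(p^2+q^2)$. For $k=p+q$ with $|k|\le 1/\ell$,*
$$g_k+|t_{pq}|\lesssim\ell,\qquad|\omega_{pq}|\lesssim\frac\ell{M^2+p^2+q^2},\qquad|t_{pq}-g_k|\lesssim\ell^3(p^2+q^2), \tag{3.1}$$
$$g_k=g+\frac{g^2|k|}{16\pi}+O(\ell^2M+\ell^3k^2), \tag{3.2}$$
$$g_0=g+g^2\Big(\frac{e_\Lambda}{32\pi^2}+\sum_{\rm low}\frac1{2p^2}\Big)+O(\ell^3M^2). \tag{3.3}$$
*In particular, $|t_{pq}-g|\lesssim\ell^2(M+|p|+|q|)$.*

*Proof.* Write $v(e_k-\omega_k)=e_k\,\nu^k(x-y)$. The minimizer is unique, so $\nu^k$ is real and even. The Euler–Lagrange equation gives the formula for $\omega_{pq}$, and $g_k=\int\nu^k$. Since $g_k\le\|v\|_1$, Cauchy–Schwarz gives $\|\nu^k\|_1\le\|v\|_1$. As $t_{pq}=\widehat{\nu^k}((p-q)/2)$, (3.1) follows.

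Let $f_0$ be the zero-energy scattering solution of $v$, so that $1-f_0=(8\pi|\cdot|)^{-1}*(vf_0)$. Evaluating $\int f_0\nu^k$ in two ways gives
$$g_k-g=\iint(vf_0)(z)\,D_k(z-z')\,\nu^k(z'),\qquad D_k(z)=\frac1{8\pi|z|}-\sum_{\substack{p+q=k\\(p,q)\notin\mathcal L}}\frac{e^{i(p-q)z/2}}{p^2+q^2}.$$
Adding $M^2$ to the denominators and then including the pairs in $\mathcal L$ changes the sum by $O(M)$. By Poisson summation, for $|z|\lesssim\ell$ the new sum equals $e^{-m|z|}/(8\pi|z|)+O(1)$, with $m^2=k^2/4+M^2/2$. Thus $D_k=|k|/16\pi+O(M+\ell k^2)$ there, which gives (3.2).

Finally, $D_0$ is smooth and even near $0$, $D_0(z)=D_0(0)+O(M^3z^2)$, and $D_0(0)$ is the bracket in (3.3). $\square$

### Pair operators

Deleting the occupation number of the zero mode embeds each $n$-particle space in the Fock space $\mathcal F_+$ of the nonzero modes. There $a_0$ acts as $\sqrt{n-\mathcal N}$. From now on $s=\sqrt{N-\mathcal N}-\sqrt N$, so that $|s|\le\mathcal N/\sqrt N$.

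Let $\varphi(x)=\sum_{\rm low}e^{ipx}a_p$. Let $\pi_k$ and $\varrho_k$ be the Fourier coefficients of $\varphi^2$ and $\varphi^*\varphi$. For $|k|\le1/\ell$ define
$$\Pi_k=\sum_{(p,q)\in\mathcal L,\ p+q=k}a_pa_q=N\delta_{k,0}+\Pi_k',\qquad \Pi_k'=2\sqrt N\,1_{k\ne0}\,a_k+\Pi_k''.$$
Thus $\Pi_k''=\pi_k+2a_ks$ for $k\neq0$, and $\Pi_0''-\pi_0$ is a function of $\mathcal N$ of size $O(\mathcal N+1)$. Sums involving these operators are restricted to $|k|\le1/\ell$.

We use (2.1) with $P=\sum e_k\Pi_k$ and $\Theta=\sum\omega_k\Pi_k$. With $w_p=N\omega_{p,-p}$, this gives
$$c_p=a_p+w_pa_{-p}^*+R_p,\qquad R_p=\sum_q\omega_{pq}a_q^*\Pi'_{p+q},$$
$$\mathcal I=\operatorname{Re}\sum_{\mathcal L}t_{pq}\langle a_pa_q\Psi,\Pi_{p+q}\Psi\rangle-\tfrac12\sum_kg_k\|\Pi_k\Psi\|^2,$$
$$\mathcal R=\sum_{p,q,r}p^2\omega_{pq}\omega_{pr}\langle a_r\Pi_{p+q}\Psi,a_q\Pi_{p+r}\Psi\rangle .$$

### Quasi-particles

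Put $\mu_p=M^2$ for low $p$ and $\mu_p=2p^2w_p$ for high $p$. By Lemma 3,
$$|\mu_p-M^2|\lesssim M^2\min\{1,\ell M+\ell^2p^2\}. \tag{3.4}$$
Let $\epsilon_p=\sqrt{(p^2+M^2)^2-\mu_p^2}$. Define canonical operators $b_p$ on $\mathcal F_+$ by
$$a_p=\gamma_pb_p+\sigma_pb_{-p}^*,\qquad\gamma_p=\sqrt{1+\sigma_p^2},\qquad2\gamma_p\sigma_p=-\mu_p/\epsilon_p,$$
and let $\Omega$ be their vacuum.

Put $u_p=(1+2M^2/p^2)^{1/4}$. For low $p$ we have $\gamma_p\mp\sigma_p=u_p^{\pm1}$ and $\epsilon_p=p^2u_p^2$. For all $p$,
$$\gamma_p\lesssim u_p,\qquad |\sigma_p|\lesssim \frac{u_pM^2}{M^2+p^2},\qquad\text{and hence}\quad\sum\sigma_p^2\lesssim M^3.$$

Define
$$d_p=M\min\{|p|,1/\ell\},\qquad\mathbb D=\sum_{p\neq0} d_pb_p^*b_p,\qquad\mathbb D_h=\sum_{\rm hard}d_pb_p^*b_p,$$
$$\mathfrak r=\zeta^2\mathbb D_h+\ell M^3(\mathcal N+M^3).$$
Let $m_p=\min\{\ell|p|,1\}$. From $n_p\le2\gamma_p^2b_p^*b_p+2\sigma_p^2(b_{-p}^*b_{-p}+1)$ we obtain
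$$\mathcal N\lesssim\mathbb D+M^3,\quad\mathfrak r\lesssim\zeta^2\mathbb D+\mathfrak e,\quad M^2\sum m_p^2n_p\lesssim\mathfrak r,\quad M^2\sum m_pn_p\lesssim L\mathfrak r. \tag{3.5}$$

## 4. Remainder estimates

In this section $\Psi\in\mathcal X_2$ and $\mathcal B=\sum_{\rm hard}\|b_p\Psi\|^2\lesssim\mathbb D_h/M^2$.

Let $\Phi$ be obtained from $\Psi$ by taking absolute values of its coefficients in the occupation basis of the $a_p$. All matrix elements of $a_p^\#$ in this basis are nonnegative. So we obtain an upper bound for an expectation or a norm by replacing $\Psi$ with $\Phi$ and kernels with nonnegative majorants. After this replacement, taking a product out of normal order only increases it. We call this *majorization*.

For even $f\ge0$ let $\phi_f(x)=\sum_{p\ne0}f_pe^{ipx}a_p$. By Cauchy–Schwarz, on $\{\mathcal W_2\le2\bar n\}$,
$$\|\phi_f^\#(x)\|^2\lesssim\bar n\|u^2f\|_2^2,\qquad\text{in particular}\quad\|\varphi^\#(x)\|\lesssim\zeta\sqrt N. \tag{4.1}$$
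Consequently
$$\sum_k\|\Pi_k'\Psi\|^2\lesssim N(\mathcal N+1), \tag{4.2}$$
and the same holds with $\Phi$ in place of $\Psi$.

Apply $\mathcal N_h\lesssim\sum_{\rm hard}b_p^*b_p+M^3$ to each vector $a_q\Psi$, and commute $b_p$ past $a_q$. This gives $\langle\mathcal N\mathcal N_h\rangle\lesssim M^2\bar n\mathcal B+M^3(\mathcal N+1)$. Hence
$$\ell\,\langle(\mathcal N+M^3)(\mathcal N_h+M^3)\rangle\lesssim\mathfrak r. \tag{4.3}$$

**Lemma 4.** *If $f$ is supported on hard momenta, then*
$$\int\|\phi_h\phi_f\Phi\|^2dx\lesssim\bar n\|u^2h\|_2^2\sum f_p^2\|b_p\Psi\|^2+\|f\sigma\|_2^2\sum h_p^2n_p+\|fh\sigma\|_1^2. \tag{4.4}$$
*If $\Psi\in\mathcal X_1$, then*
$$\ell\langle\mathcal N^2\rangle+\ell\sum_k\big(\|\pi_k\Psi\|^2+\|\varrho_k\Psi\|^2+\|\Pi_k''\Psi\|^2\big)\lesssim\zeta^2L\,\mathbb D+\mathfrak e. \tag{4.5}$$

*Proof.* Put $\check b_p=\gamma_pa_p-|\sigma_p|a_{-p}^*$. The reverse triangle inequality, applied to each coefficient, gives $\|\check b_p\Phi\|\le\|b_p\Psi\|$.

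Write $\phi_f=\beta_1+\beta_2^*$, where $\beta_1=\sum f_p\gamma_pe^{ipx}\check b_p$ and $\beta_2=\sum f_p|\sigma_p|e^{ipx}\check b_p$. The commutation relations give
$$\|\phi_h\phi_f\Phi\|^2\lesssim\|\phi_h\beta_1\Phi\|^2+\|\phi_h\beta_2\Phi\|^2+\|f\sigma\|_2^2\|\phi_h\Phi\|^2+\|fh\gamma\sigma\|_1^2 .$$
Apply (4.1) to the first two terms and integrate. This proves (4.4).

For (4.5), use the same inequality with $\Psi$, the operators $b_p$, and $f=h=1_{\rm low}$. Summing over low momenta, $\sum_{p+q=k}p^{-2}|q|^{-1}\lesssim L$. Therefore
$$\sum_k\Big\|\sum_{p+q=k}\gamma_pa_qb_p\Psi\Big\|^2\lesssim L\sum_{p,q}p^2\gamma_p^2|q|\,\|a_qb_p\Psi\|^2\lesssim LM\bar n\,\mathbb D,$$
and likewise with $\sigma_p$. Since $\ell M\bar n\asymp\zeta^2$, this bounds the $\pi_k$ term.

The other terms follow from $\sum\|\varrho_k\Psi\|^2\le\sum\|\pi_k\Psi\|^2+CM^3\mathcal N$, from $\mathcal N^2\le2\varrho_0^2+2\mathcal N\mathcal N_h$, and from (4.3). $\square$

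**Lemma 5.** *Let $\mathcal T=\sum K(p_1,\dots,p_n)a_{p_1}^\#\cdots a_{p_n}^\#$ be normally ordered and conserve momentum, with all $p_i\ne0$ and $2\le n\le6$. Suppose that*
$$|K|\lesssim M^4N^{1-n/2}\,p_{\max}^{-2}\,1(p_{\max}>M/4),\qquad p_{\max}=\max|p_i|.$$

1. *If $n=3$ and $\mathcal T$ contains both creators and annihilators, then $|\langle\mathcal T\rangle|\lesssim\langle\mathfrak r\rangle^{1/2}\langle\mathbb D_h\rangle^{1/2}$.*
2. *If $n\ge4$ and at most two momenta are high, then $|\langle\mathcal T\rangle|\lesssim\zeta^{n-4}\mathfrak r$.*
3. *Suppose there are at least two creators and two annihilators. Suppose that in each of these two groups at most two momenta are high and at most one exceeds $1/\ell$. Then $|\langle\mathcal T\rangle|\lesssim\zeta^{n-4}L\mathfrak r$.*
4. *If $n=2$, or $\mathcal T$ is as in 1, then $\mathcal T$ times a function of $\mathcal N$ of size $O((\mathcal N+1)/N)$ has expectation $O(\mathfrak r)$.*

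*In 2 and 3, bounded functions of $\mathcal N$ may be inserted.*

*Proof.* Decompose into the regions $Q<p_{\max}\le2Q$, with $Q\in\frac M42^{\mathbb N_0}$. By momentum conservation, the two largest momenta lie in the support of $f=1(Q/5<|p|\le2Q)$, so they are hard. Put $Z=\bar n\mathcal B+\mathcal N+M^3$. Then $M^5Z/N\lesssim\mathfrak r$.

*1.* Substitute $a=\gamma b+\sigma b^*$ in the factor of largest momentum. The resulting $b^\#$ commutes with the other two factors, since a nonzero commutator would force the third momentum to vanish. Let it act as an annihilator on the left or right vector, and apply Cauchy–Schwarz.

After majorization, the squared norm of the other two factors acting on $\Psi$ is $O(Q^3Z)$. Indeed:

- For two annihilators, this is (4.4) with $h=1(|p|\le2Q)$.
- One creator adds $O(Q^3\mathcal N)$.
- Two creators add a further $O(Q^6)$. They occur only with the factor $\sigma^2\lesssim M^4/Q^4$, and $M^4Q^2\lesssim Q^3M^3$.

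Hence $|\langle\mathcal T\rangle|\lesssim M^4N^{-1/2}\sum_QQ^{-1/2}(\mathcal BZ)^{1/2}$, which is the claim.

*2.* Majorize by a product of two fields $\phi_f^\#(x)$ and $n-2$ fields $\varphi^\#(x)$. Reorder it as
$$\langle\varphi^\#\phi_f^\#\Phi,\ (\varphi^\#)^{n-4}\varphi^\#\phi_f^\#\Phi\rangle,$$
with at most one of the two displayed $\phi_f^\#$ a creator. By (4.4) and the commutation relations,
$$\int\|\varphi^\#\phi_f\Phi\|^2\lesssim M^3Z,\qquad\int\|\varphi^\#\phi_f^*\Phi\|^2\lesssim Q^3Z.$$
With (4.1), the total is at most $C\zeta^{n-4}M^4N^{-1}\sum_QM^{3/2}Q^{-1/2}Z\lesssim\zeta^{n-4}\mathfrak r$.

*3.* By 2 we may assume that three momenta are high, so each group contains a high one. Let $Q_1,Q_2\ge M$ be the dyadic sizes of the largest momenta in the two groups. Keep the two largest momenta of each group, and bound the remaining low fields by (4.1).

For a kept pair, use (4.4) with $f=1(Q<|p|\le2Q)$ and $h=1(|p|\le\min\{2Q,1/\ell\})$. Its squared norm is at most a constant times
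$$F_Q=\bar n\min\{Q,1/\ell\}^3\sum_{Q<|p|\le2Q}\|b_p\Psi\|^2+M^4Q^{-1}\mathcal N+M^4Q^2\,1(Q\le1/\ell).$$
Schur's test gives
$$\sum_{Q_1,Q_2}\frac{(F_{Q_1}F_{Q_2})^{1/2}}{\max\{Q_1,Q_2\}^2}\lesssim\sum_QQ^{-2}F_Q\lesssim\frac{\bar n\,\mathbb D_h}M+M\mathcal N+M^4L.$$
Multiplying by $\zeta^{n-4}M^4/N$ proves the claim.

*4.* For $\Psi_1,\Psi_2\in\mathcal X_2$ we have
$$|\langle\Psi_1,\mathcal T\Psi_2\rangle|\lesssim M^2\prod_i\|(\mathcal N_h+M^3)^{1/2}\Psi_i\|.$$
For $n=2$ this is Cauchy–Schwarz. For $a^*a^*a$, move the larger creator, which is hard, to the left vector. One of the other two momenta is hard. By (4.1), these two factors have squared norm at most $CQ^3(\bar n\mathcal N_h+\mathcal N)\lesssim Q^3\bar n(\mathcal N_h+M^3)$, and the sum over $Q$ converges.

Now distribute the function of $\mathcal N$ between the two vectors and use (4.3). $\square$

Two kinds of expression recur below. Both conserve momentum, and $Q$ denotes the largest displayed momentum.

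- **Type A:** $\sum K\,a_p^*a_q^\#\Pi_k'$, with $|K|\lesssim\ell M^2Q^{-2}1(Q>M)$.
- **Type B:** $\sum K\,\Pi_k'^*a_r^*a_q\Pi_{k'}'$, with $|K|\lesssim\ell^2Q^{-2}1(Q>M/2)$.

The operator $\Pi_k'$ is a sum of $2\sqrt Na_k$, of $\pi_k$, and of $N\delta_{k,0}$ or $\sqrt Na_k$ times a function of size $O((\mathcal N+1)/N)$. Lemma 5 therefore gives two facts.

- Type A is $O(\mathfrak r+\langle\mathfrak r\rangle^{1/2}\langle\mathbb D_h\rangle^{1/2})$.
- In type B, the term with both $\Pi'$ replaced by $2\sqrt Na$ is $O(L\mathfrak r)$. All other terms are $O(\mathfrak r)$.

## 5. The energy as a sum of squares

For low $p$ put $X_p=a_p+a_{-p}^*$ and $Y_p=a_p-a_{-p}^*$, so that $b_p=\frac12(u_pX_p+u_p^{-1}Y_p)$. Define
$$y_p=N^{-1/2}(\varrho_p+sa_p+a_{-p}^*s),\qquad\tau_p=\frac{2M^2}{p^2+2M^2},$$
$$\mathcal E_p=\epsilon_p\|(b_p+\tfrac12u_p\tau_py_p)\Psi\|^2+\tfrac14p^2\tau_p\|y_p\Psi\|^2 .$$

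For high $p$ write $a_p+w_pa_{-p}^*=\alpha_pb_p+\beta_pb_{-p}^*$. By (3.4),
$$\alpha_p\asymp1,\qquad|\alpha_p-1|\lesssim|\sigma_p|,\qquad|\beta_p|\lesssim M^4/p^4,\qquad p^2w_p^2\le M^2/2.$$
Define
$$\mathcal E_p=p^2\|(\alpha_pb_p+R_p)\Psi\|^2+(\epsilon_p-p^2\alpha_p^2)\|b_p\Psi\|^2 .$$
Here $\epsilon_p-p^2\alpha_p^2=p^2\beta_p^2+(M^2-p^2w_p^2)(\gamma_p^2+\sigma_p^2)\asymp M^2$.

Finally set
$$\mathcal E=\mathcal V+\sum_{p\neq0}\mathcal E_p+\frac g2\sum_{\rm high}\|\varrho_p\Psi\|^2,\qquad\mathcal U=\sum_{\rm high}p^2\|(\alpha_pb_p+R_p)\Psi\|^2,$$
$$\mathcal Y=\frac{Ng^2}{8\pi}\sum_{|k|\le1/\ell}|k|n_k-4N\sum_{p\ {\rm high}}\ \sum_{q,r\ne-p}p^2\omega_{pq}\omega_{pr}\,a_{p+q}^*a_r^*a_qa_{p+r}.$$

**Proposition 6.** *On $\mathcal X_2$,*
$$\langle H\rangle=E^{\rm Bog}+\mathcal E+\langle\mathcal Y\rangle+O\big(\mathfrak r+\langle\mathfrak r\rangle^{1/2}\langle\mathbb D_h\rangle^{1/2}\big),\qquad|\langle\mathcal Y\rangle|\lesssim L\mathfrak r, \tag{5.1}$$
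$$|\langle H\rangle-E^{\rm Bog}-\mathcal E|\le\tfrac12\mathcal E+CL\mathfrak e,\qquad M\mathcal W_1\lesssim\mathcal E+M^4. \tag{5.2}$$
*On $\mathcal X_1$,*
$$\mathbb D\lesssim\mathcal E+L\mathfrak e,\qquad0\le\mathcal E-\mathcal U\lesssim\mathcal V+M^2\sum\|b_p\Psi\|^2+\zeta^2L\mathbb D+\mathfrak e. \tag{5.3}$$

*Proof.* Write $\approx$ for equality up to the error in (5.1). The bound on $\mathcal Y$ follows from (3.5) and Lemma 5(3).

*The term $\mathcal I$.* Replacing $t_{pq}$ by $g_{p+q}$ costs at most $C\ell^3\sum(M^2+k^2)\|\Pi_k\Phi\|^2\lesssim\mathfrak r$, by (4.2) and (3.5). This leaves $\frac12\sum g_k\|\Pi_k\Psi\|^2$.

We have $|\langle\Pi_0'\rangle|\lesssim\mathcal N+M^3$, and $\Pi_k^*\Pi_k=4(N-\mathcal N)n_k$ for $|k|>2M$. So (3.2), (3.5), (4.2) and (4.3) give
$$\mathcal I\approx\frac g2\sum_k\|\Pi_k\Psi\|^2+\frac{g_0-g}2N^2+\frac{Ng^2}{8\pi}\sum_{|k|\le1/\ell}|k|n_k.$$

Next,
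$$\sum_ke^{ikx}\Pi_k=(a_0+\varphi)^2+2a_0\sum_{M<|k|\le1/\ell}e^{ikx}a_k .$$
In $\frac g2\sum\|\Pi_k\Psi\|^2$, the cross term of these two parts is covered by Lemma 5(1) and (4). Let $\rho_k$ be the Fourier coefficients of $(a_0+\varphi)^*(a_0+\varphi)$, and let $m$ be the number of low momenta. Then
$$\int(a_0+\varphi)^{*2}(a_0+\varphi)^2=\sum_k\rho_k^*\rho_k-(m+1)\rho_0.$$
Here $\rho_0=N-\sum_{\rm high}n_p$. Also $\rho_p=\sqrt N(X_p+y_p)$ for low $p$, and $\rho_p=\varrho_p$ for high $p$. Using (4.3), and (3.5) for momenta above $1/\ell$, we obtain
$$\frac g2\sum_k\|\Pi_k\Psi\|^2\approx\frac g2N(N-1)+\frac{M^2}2\sum_{\rm low}\big(\|(X_p+y_p)\Psi\|^2-1\big)+\sum_{\rm high}\Big(M^2n_p+\frac g2\|\varrho_p\Psi\|^2\Big).$$

*The term $\mathcal R$.* The commutation relations give
$$\|R_p\Psi\|^2=\sum_q\omega_{pq}^2\|\Pi'_{p+q}\Psi\|^2+\sum_{q,r}\omega_{pq}\omega_{pr}\langle a_r\Pi'_{p+q}\Psi,a_q\Pi'_{p+r}\Psi\rangle. \tag{5.4}$$
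When summed over $p$ with any weight $O(M^2+p^2)$, the last term is of type B.

For low $p$ we have $w_p=0$. In $p^2\|c_p\Psi\|^2$, the last term of (5.4) then cancels the corresponding part of $\mathcal R$. The first term of (5.4) contributes $O(\mathfrak r)$ in total, by (4.2). The cross term $\sum_{\rm low}p^2a_p^*R_p$ is of type A. So only $\sum_{\rm low}p^2n_p$ remains.

The high-$p$ part of $\mathcal R$ equals $\sum p^2w_p^2n_p$ plus terms of types A and B. Their only contribution to $-\mathcal R$ beyond the error is the quartic part of $\mathcal Y$.

*Low momenta.* We use the exact identity
$$\tfrac{p^2}4\|X_p\Psi\|^2+\tfrac{M^2}2\|(X_p+y_p)\Psi\|^2=\tfrac{p^2+2M^2}4\|(X_p+\tau_py_p)\Psi\|^2+\tfrac{p^2\tau_p}4\|y_p\Psi\|^2 .$$
We have $[X_{-p},Y_p]=-2$. Since $\varphi$ has no zero mode, $[\varrho_{-p},Y_p]=0$, and therefore $[y_{-p},Y_p]=O((\mathcal N+1)/N)$. Also $X_p^*X_p+Y_p^*Y_p=2(n_p+n_{-p}+1)$. It follows that
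$$\sum_{q=\pm p}\Big(q^2n_q+\tfrac{M^2}2\|(X_q+y_q)\Psi\|^2\Big)=\epsilon_p-p^2+\mathcal E_p+\mathcal E_{-p}+O\Big(\epsilon_p\frac{\mathcal N+1}N\Big). \tag{5.5}$$
These errors sum to $O(\mathfrak r)$.

*High momenta.* By the choice of $\gamma_p$ and $\sigma_p$,
$$\sum_{\rm high}\Big(p^2\|c_p\Psi\|^2+(M^2-p^2w_p^2)n_p\Big)=\sum_{\rm high}\Big(\mathcal E_p+\frac{\epsilon_p-p^2-M^2}2+\frac{\mu_p^2}{4p^2}+2p^2\beta_p\operatorname{Re}\langle b_{-p}R_p\rangle\Big).$$
After normal ordering in the $a$'s, the last term is of type A, apart from a contraction $O(\ell M^3)\langle\Pi_0'\rangle=O(\mathfrak r)$.

Replacing $\mu_p$ by $M^2$ in the constant costs at most $C\sum_{\rm high}M^2p^{-4}|\mu_p^2-M^4|\lesssim\mathfrak e$. By (3.3), all the constants then add up to $E^{\rm Bog}+O(\mathfrak e)$. This proves (5.1).

*Closing the estimates.* By (5.4), (4.2) and $\sum_pd_p\omega_{p,k-p}^2\lesssim\ell^2ML$, we have $\sum d_p\|R_p\Psi\|^2\lesssim L\mathfrak r$. For momenta that are both low and hard, $M^2\|b_p\Psi\|^2\lesssim\mathcal E_p$. Hence
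$$\mathbb D_h\lesssim\mathcal E+L\mathfrak r .$$

By (5.5), $p^2n_p\le\mathcal E_p+\mathcal E_{-p}+C\epsilon_p$ for low $p$. Also $\sum_{\rm high}n_p\lesssim\mathcal E/M^2+M^3$. Thus
$$\mathcal N\lesssim\mathcal E+M^3,\qquad M\mathcal W_1\lesssim\mathcal E+M^4.$$
Since $\zeta^2L\to0$, these bounds give $\mathfrak r\lesssim\zeta^2\mathcal E+\mathfrak e$, and (5.2) follows.

On $\mathcal X_1$, (4.5) gives $M^2\sum\|y_p\Psi\|^2\lesssim\zeta^2L\mathbb D+\mathfrak e$. As $\epsilon_p\asymp d_p$ and $\epsilon_pu_p^2\le3M^2$ for low $p$, (5.3) follows. $\square$

## 6. The trial state

Consider triples of nonzero momenta with $p+q+r=0$. Put $S=p^2+q^2+r^2$, and let $p_{\min}$ be the smallest of $|p|,|q|,|r|$. Define the following functions of the triple, together with their cyclic permutations:
$$\mathsf f_r=2\sqrt N\omega_{pq}\sigma_r,\qquad F=-\frac1S\sum_{\rm cyc}(p^2+q^2)\mathsf f_r,$$
$$\mathsf h_p=F+\mathsf f_q+\mathsf f_r=-\mathsf f_p+\frac1S\sum_{\rm cyc}r^2\mathsf f_r .$$
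They vanish unless $S>M^2$ and $p_{\min}\le1/\ell$. By (3.1),
$$|\mathsf f_r|\lesssim\frac{\sqrt N\ell|\sigma_r|}S,\qquad|\mathsf h_p|\lesssim\frac{\sqrt N\ell M^2}{p^2S},\qquad\sum_{\rm cyc}p^2\mathsf h_p=0 . \tag{6.1}$$
Summation gives $\sum\gamma_p^2F^2\lesssim\eta^2$ and $\sum d_pF^2\lesssim L\mathfrak e$. Since $g_k\lesssim\ell$, also $\sum SF^2\lesssim M^5$.

**Summation rule.** Suppose a summand has the support just described and is $O(\mathfrak e\,p_{\min}^{-2}S^{-2})$. A dyadic region $p_{\min}\asymp Q'$, $\sqrt S\asymp Q$ then contributes $O(\mathfrak e\,Q'/Q)$. This has three consequences.

- The whole sum is $O(L\mathfrak e)$.
- Triples with some momentum outside $(M,1/\ell]$ contribute $O(\mathfrak e)$.
- On the remaining triples, a relative error $O(M/p_{\min}+\ell\sqrt S)$ contributes $O(\mathfrak e)$.

In particular, $W:=\frac12\sum p^2\mathsf h_p^2\lesssim L\mathfrak e$.

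**Proposition 7.** *There is a unit vector $\Psi\in\mathcal X_1$ with*
$$\|\Psi-\Omega\|\lesssim\eta,\qquad\mathbb D\lesssim L\mathfrak e,\qquad\mathcal E\le W+C\sqrt L\,\mathfrak e.$$
*Consequently $E_N\le E^{\rm Bog}+CL\mathfrak e$.*

*Proof.* For a large fixed $J$, put
$$\mathcal A=\frac16\sum Fb_p^*b_q^*b_r^*,\qquad\Xi=\sum_{j\le J}\frac{\mathcal A^j\Omega}{j!}.$$
For the moment, replace all square roots representing $a_0$ by Taylor polynomials in $\mathcal N/N$ of large fixed degree. Then every vector below has a bounded number of quasi-particles.

On such vectors, polynomials in the $b^*$ are bounded by a constant times the $\ell^2$-norm of their kernels, and $\|\sum b_q^*\Theta_q\|^2\lesssim\sum\|\Theta_q\|^2$. Moreover $\varphi(x)=O(M^{3/2})$ and $\mathcal N=O(M^3)$ in norm. Hence
$$\|\Xi-\Omega\|\lesssim\eta,\qquad\sum\gamma_p^2\|b_p\Xi\|^2\lesssim\eta^2,\qquad\langle\Xi,\mathbb D\Xi\rangle\lesssim L\mathfrak e.$$
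With the convention $\sigma_0=0$, it follows that
$$\Pi_k'\Xi=2\sqrt N\sigma_kb_{-k}^*\Xi+\Upsilon_k,\qquad\sum\|\Upsilon_k\|^2\lesssim M^6.$$
We use $b_p\Xi=[b_p,\mathcal A]\Xi$ and its iterate. The terms omitted because the series is truncated contribute $O(\eta^{2J-2}M^5)$ to $\mathcal U$ and $\mathcal V$. This is $O(\mathfrak e)$ for large $J$.

*The form $\mathcal U$.* We have
$$(\alpha_pb_p+R_p)\Xi=\frac{\alpha_p}2\sum_{q,r}\mathsf h_pb_q^*b_r^*\Xi+\sum_{q,r}\mathsf f_r\,b_r^*\big((\gamma_q-\alpha_p)b_q^*+\sigma_qb_{-q}\big)\Xi+\sum_q\omega_{pq}a_q^*\Upsilon_{p+q}.$$
We estimate the three terms in the squared norm $\sum_{\rm high}p^2\|\cdot\|^2$.

- The first gives $W+O(\mathfrak e)$, by the summation rule.
- The second gives at most $C\sum p^2\mathsf f_r^2(\sigma_p^2+\sigma_q^2)\lesssim\mathfrak e$.
- In the third, write $a_q^*=\gamma_qb_q^*+\sigma_qb_{-q}$. Since $\sum_{p+q=k}p^2\omega_{pq}^2\gamma_q^2\lesssim\ell$ and $\sum_qp^2\omega_{pq}^2\sigma_q^2\lesssim\ell$, it gives at most $C\ell\sum\|\Upsilon_k\|^2\lesssim\mathfrak e$.

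Thus $\mathcal U=W+O(\sqrt L\,\mathfrak e)$.

*The form $\mathcal V$.* With $\phi_x=a_x-a_0$,
$$\psi_{xy}=\Big(\phi_x+\phi_y-2\sum_{0<|k|\le1/\ell}e_ka_k\Big)a_0-\sum_ke_k\pi_k+\phi_x\phi_y+\sum_k\omega_k\Pi_k .$$
On the support of $v$, the coefficient of $a_k$ in the first bracket is $O(m_k)$. By (3.5), that term contributes $O(\mathfrak e)$. So do $\sum e_k\pi_k\Xi$ and $\sum\omega_k\Upsilon_k$, because $\iint v|\omega_k|^2\lesssim\ell$.

Normal order $\phi_x\phi_y$ in the $b$'s. Its constant combines with $N\omega_0$ to give at most $\sum|\gamma_p\sigma_p+w_p|\lesssim M^3$. Terms containing $\sigma$ or $\gamma-1$ contribute $O(\mathfrak e)$, since both sequences have $\ell^2$-norm $O(M^{3/2})$.

With $b_x=\sum e^{ipx}b_p$, what remains of $\psi_{xy}\Xi$ is
$$[b_x,\mathcal A][b_y,\mathcal A]\Xi+\sum(F+\mathsf f_r)e^{ipx+iqy}b_r^*\Xi .$$
The first vector has norm $O(\eta^2)$. For the second,
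$$|F+\mathsf f_r|\le|\mathsf f_p|+|\mathsf f_q|+r^2|\mathsf f_r|/S,$$
and $\mathsf f_p=0$ for $|p|>1/\ell$. Therefore, for fixed $r$,
$$\sum_p|F+\mathsf f_r|\lesssim\sqrt N\ell M^2\min\{|r|^{-1},\ell^{-1}r^{-2}\}.$$
So the second vector has squared norm $O(N\ell M^4)=O(M^6)$. Hence $\mathcal V\lesssim\mathfrak e$.

*Truncation.* Let $\Psi$ be $1(\mathcal N\le\bar n)\Xi$, normalized. Each of the vectors $\Xi$, $a_p\Xi$ and $\phi_x\phi_y\Xi$ satisfies $\|\mathcal N^j\cdot\|\le C_jM^{3j}\|\cdot\|$ for all $j$, and $\bar n\ge N^\varepsilon M^3$.

In the norms defining $\mathcal U$ and $\mathcal V$, the operators $\alpha_pb_p+R_p-a_p$ and $\psi_{xy}-\phi_x\phi_y$ are bounded by $N^C(\mathcal N+1)^C$. The truncation therefore changes all the quantities above negligibly. On $\{\mathcal N\le\bar n\}$, restoring the square roots costs $O(\mathfrak e)$ if the Taylor degree is large. Now apply (5.3) and (5.2). $\square$

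## 7. Localization

Let $H_1$ be the operator obtained by restricting the form of $H$ to $\mathcal X_1$. Put $\|\Psi\|_H^2=\langle\Psi,(H+NM^2)\Psi\rangle$.

**Lemma 8.** *There is $\Gamma\asymp M\bar n$ with the following properties.*

1. *The eigenvalues of $H$ below $E_N+\Gamma/4$ differ negligibly from the corresponding eigenvalues of $H_1$.*
2. *Uniformly for unit vectors in the spectral subspace $\{H_1\le E_N+\Gamma/2\}$, the norm $\|1(\mathcal W_1>\bar n/2)\Psi\|_H$ is negligible.*
3. *Functions of $\mathcal W_1$ or $\mathcal W_2$ that are bounded by $1$ have norm at most $N^C$ with respect to $\|\cdot\|_H$.*

*Proof.* Let $\mathcal W$ be $\mathcal W_1$ or $\mathcal W_2$, and let $\mathcal W'$ be the contribution of particles $3,\dots,N$. Write $\chi(\mathcal W)=\chi(\mathcal W'+2)+D$. The first term commutes with $v_{12}$ and with $D$. The operator $D$ vanishes unless $|p_1|\le M$ or $|p_2|\le M$.

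For a vector $\Theta$ supported in $|p_1|\le M$, Cauchy–Schwarz in $p_1$ gives
$$\|v_{12}^{1/2}\Theta\|^2\lesssim\ell\,\langle\Theta,(1+Mp_1^2)\Theta\rangle.$$
This proves 3.

Now let $\chi$ be a fixed smooth function of $\mathcal W/\bar n$ that is constant above $1/2$. Then $\|D\|\lesssim1/\bar n$, and $D$ is supported in $\{\mathcal W\le\bar n\}$. On that subspace, bosonic symmetry gives $Mp_1^21(|p_1|\le M)\le M^3\bar n/N\le1$ in expectation. Hence $\|v_{12}^{1/2}D^j\Psi\|\lesssim\sqrt\ell\,\bar n^{-j}$ for $j=1,2$. Summing $[D,[D,v_{12}]]$ over pairs yields
$$|\langle\Psi,[\chi,[\chi,H]]\Psi\rangle|\lesssim\bar n^{-2}\|\Psi\|_H^2. \tag{7.1}$$

Consider three choices of a space $\mathcal Z$ and an operator $\mathcal W$: the whole space with $\mathcal W_2$, then $\mathcal X_2$ with $\mathcal W_1$, then $\mathcal X_1$ with $\mathcal W_1$. In each case,
$$H-E_N\ge\Gamma:=cM\bar n\quad\text{on }\mathcal Z\cap\{\mathcal W\ge\bar n/4\}.$$
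This follows from Proposition 7, together with Lemma 2 and $E^{\rm Bog}=\frac12gN^2+O(M^5)$ in the first case, and (5.2) in the others.

Let $\mathcal P$ be the spectral projection of the restriction of $H$ to $\mathcal Z$ onto energies at most $E_N+\Gamma/2$. Choose smooth cutoffs $\chi_0,\dots,\chi_J$ of $\mathcal W/\bar n$ that vanish below $1/4$ and equal $1$ above $1/2$, with $\chi_{j-1}=1$ near $\operatorname{supp}\chi_j$. Let $z_j$ be the supremum of $\langle\chi_j\Psi,(H-E_N)\chi_j\Psi\rangle$ over unit vectors $\Psi\in\operatorname{Ran}\mathcal P$. Then $z_j\ge\Gamma\|\chi_j\mathcal P\|^2$ and $z_0\le N^C$.

Since $H$ changes $\mathcal W$ by at most $2$, the IMS formula and (7.1) give
$$z_j\le\tfrac12\Gamma\|\chi_j\mathcal P\|^2+C\bar n^{-2}(1+NM^2/\Gamma)z_{j-1}\le\tfrac12z_j+CN^{-\varepsilon}z_{j-1}.$$
As $J$ is arbitrary, $1(\mathcal W>\bar n/2)\mathcal P$ is negligible in the form norm. The third case gives 2. The first two cases and the min–max principle give 1. $\square$

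## 8. Approximate lowering operators

On $\mathcal X_1$ put $\|\Psi\|_*^2=\|\Psi\|^2+M^{-2}\langle\Psi,(H-E_N)\Psi\rangle$. Let $\delta=\sqrt{\bar n/N}$ and $I=\{k:0<|k|\le M/2\}$. For $k\in I$ define
$$Z_k=\sum_{p+q=k}\omega_{pq}a_pa_q,\qquad A_k=N^{-1/2}(a_0^*a_k-a_0^{*2}Z_k),\qquad B_k=\gamma_kA_k-\sigma_kA_{-k}^* .$$
The operators $B_k^\#$ are sums of rank-one one- and two-body operators. These are built from functions of finite energy and constant one-particle density. Hence $B_k^\#$ has norm at most $N^C$ with respect to $\|\cdot\|_H$, and its commutator with $H$ is defined as a form.

**Proposition 9.** *If $\Theta,\Psi\in\mathcal X_1$ and $\|\Theta\|_*,\|\Psi\|_*\le1$, then*
$$\|(B_k-b_k)^\#\Psi\|\lesssim u_k\delta,\qquad|\langle\Theta,([B_k,H]-\epsilon_kB_k)\Psi\rangle|\lesssim u_kM^2\delta .$$

*Proof.* By Propositions 6 and 7, (3.5) and (4.5), both vectors satisfy
$$\mathbb D+\mathcal V\lesssim M^2,\qquad\mathcal N\lesssim M^3,\qquad\langle\mathcal N^2\rangle+\sum_{k'}\|\Pi_{k'}''\Psi\|^2\lesssim N .$$
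In particular $\mathcal B\lesssim1$, $\|s\Psi\|\lesssim1$ and $\|(a_0^2-N)\Psi\|\lesssim\sqrt N$.

*Step 1: two bilinear bounds.* If $p+q=k$ and one of $p,q$ is high, then both are hard. For bounded coefficients $K$ supported on pairs of hard momenta, we claim
$$\Big|\sum_qK_q\langle a_q\Theta,a_{q+k}\Psi\rangle\Big|\lesssim M^{3/2},\qquad\Big\|\Big(\sum_{p+q=k}K_q\omega_{pq}a_pa_q\Big)^\#\Psi\Big\|\lesssim\frac{\sqrt{\bar n}}N . \tag{8.1}$$
Expand in the $b$'s. The two factors commute because $k\ne0$. The first bound then follows from $\mathcal B\lesssim1$ and $\sum\sigma_p^2\lesssim M^3$.

For the second, note that $|\omega_{pq}|\lesssim1/N$ and $\sum_{p+q=k}\omega_{pq}^2\lesssim M^3/N^2$. Hence
$$\sum_{p+q=k}\omega_{pq}^2(n_q+n_{-q}+1)\lesssim\bar n/N^2\quad\text{on }\{\mathcal W_2\le2\bar n\}.$$
Terms containing an annihilator $b$ are bounded by this inequality, $\mathcal B\lesssim1$ and Cauchy–Schwarz. The term $b^*b^*$ reduces to $bb$ by the commutation relations, with an extra squared norm $O(M^3/N^2)$.

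The $Z$-terms in $B_k-b_k$ are therefore $O(u_k\delta)$ on $\Psi$. The rest equals $N^{-1/2}(sb_k+\sigma_k[s,a_{-k}^*])$. Here $|s|\lesssim M\bar n/\sqrt N$, $\|b_k^\#\Psi\|\lesssim u_k$, and $[s,a^*]=O(N^{-1/2})a^*$. Since $M\delta\le1$, the first claim follows, also for the adjoint.

*Step 2: the commutator.* Let $T_{pq}=\iint e^{-ipx-iqy}v(x-y)a_xa_y$. Then $[a_p,H]=p^2a_p+\sum_qa_q^*T_{pq}$, and so
$$\sqrt N[A_k,H]=k^2a_0^*a_k+I_1+\dots+I_5,$$
where
$$I_1=a_0^{*2}\Big[T_{k0}-\sum_{p+q=k}\omega_{pq}\big((p^2+q^2)a_pa_q+T_{pq}\big)\Big],\qquad I_2=a_0^*\sum_{q\ne0}a_q^*T_{kq},$$
$$I_3=-\sum_qT_{0q}^*a_qa_k,\qquad I_4=\Big(2\sum_qa_q^*T_{0q}a_0+T_{00}\Big)^*Z_k,$$
$$I_5=-2a_0^{*2}\sum_{p+q=k}\sum_r\omega_{pq}a_r^*a_qT_{pr}.$$

Put $\psi'_{xy}=\psi_{xy}+\sum_{k'}(e_{k'}-\omega_{k'})\Pi''_{k'}$, and let $T'_{pq}$ be the Fourier coefficients of $v\psi'$. Then
$$T_{pq}=t_{pq}\big(N\delta_{p+q,0}+2\sqrt N1_{p+q\ne0}a_{p+q}\big)+T'_{pq}, \tag{8.2}$$
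$$\iint v\|\psi'_{xy}\Psi\|^2\lesssim M^2,\qquad\sup_p\sum_q\|T'_{pq}\Psi\|^2\lesssim\ell M^2 .$$

Write $\simeq$ when matrix elements between $\Theta$ and $\Psi$ differ by $O(M^2\sqrt{\bar n})$. In particular, errors $O(M^{7/2})$ are allowed. We have $k^2a_0^*a_k\simeq\sqrt Nk^2a_k$.

**The term $I_1$.** By the equation for $\omega_k$, the bracket equals
$$\sum_{(p,q)\in\mathcal L,\ p+q=k}t_{pq}a_pa_q+\iint v\,\bar e_k\Big(\cos\frac{k(x-y)}2-1\Big)a_xa_y .$$
On $\Psi$, the integral has norm $O(\ell^2M^4)$, since $\langle H\rangle\lesssim NM^2$. Replacing $t_{pq}$ by $g$ costs $O(\ell^2M\sqrt NM^{3/2})$, by majorization and (4.2). After multiplication by $N$, both errors are allowed. Replacing $a_0^{*2}$ by $N$ and dropping $2a_ks$ costs $O(M^{7/2})$. Thus
$$I_1\simeq M^2(2\sqrt Na_k+\pi_k).$$

**The term $I_2$.** Insert (8.2). The part with $T'$ is $O(\sqrt{NM^3}\sqrt{\ell M^2})=O(M^{7/2})$. In the other parts, replacing $a_0^*$ by $\sqrt N$ costs $O(M^{7/2})$. Terms with a high momentum are $O(M^{7/2})$, by (8.1). For low momenta, $t_{kq}=g+O(\ell^2M)$. Hence
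$$I_2\simeq M^2(\sqrt Na_{-k}^*+2\varrho_k).$$

**The terms $I_3$ and $I_4$.** By (8.2),
$$\sum_{q\ne0}\|T_{0q}\Theta\|^2\lesssim\ell M^5,\qquad\|(T_{00}-M^2)\Theta\|\lesssim M\sqrt\ell.$$
Since $\sum_{q\neq0}\|a_qa_k\Psi\|^2\lesssim N$, we get $I_3\simeq-M^2\sqrt Na_k$. The matrix element of $I_4$ is $O(NM^2\|Z_k\Psi\|)$, so $I_4\simeq0$ by (8.1).

**The term $I_5$.** Put $\Theta'=a_0^2\Theta/N$ and insert (8.2). There are four contributions.

- *The part $T'$.* With $\mathsf a(x)=\sum_{p+q=k}\omega_{pq}e^{-ipx}a_q$, it is at most $CNM\big(\iint v\|\mathsf a(x)^*a_y\Theta'\|^2\big)^{1/2}$. Write $a_y=a_0+\phi_y$. The two parts of the integral are $O(\ell M^3/N)$ and, by (4.1), $O(\ell M^6\bar n/N^2)$. The second improves to $O(\ell M^3\cdot\bar nM^3/N^2)=O(\zeta^2\ell M^3/N)$ on inserting the definition of $\zeta$. So this contribution is $O(M^{7/2})$.
- *The part $N\delta_{p+r,0}$.* Its coefficients are $O(M^2)$. Replacing $\Theta'$ by $\Theta$ costs $O(M^2\bar n/\sqrt N)$. Then (8.1) gives $O(M^{7/2})$.
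- *The part $2\sqrt Na_{p+r}$ with $r=0$.* This is $O(M^2\sqrt{\bar n})$, by (8.1).
- *The same part with $r\ne0$.* Let $f_p=\ell p^{-2}1(|p|>M/2)$. Majorization bounds it by $CN^{3/2}\ell M^{3/2}\big(\int\|\phi_f(x)\phi_x\Phi\|^2\big)^{1/2}$. Split $\phi_x$ into its low and high parts. Apply (4.4) with hard weight $f$ in the first case and hard weight $1_{\rm high}$ in the second. The integral is $O(\bar nM^3/N^2)$, so this contribution is $O(\eta M^2\sqrt{\bar n})$.

Thus $I_5\simeq0$. Adding the terms, we have, in matrix elements,
$$[A_k,H]=(k^2+M^2)a_k+M^2a_{-k}^*+M^2N^{-1/2}(\pi_k+2\varrho_k)+O(M^2\delta).$$

*Step 3: cancellation at low momenta.* Summing over low $p,q$, we have $\pi_k-\pi_{-k}^*=\sum_{p+q=k}X_pY_q$. Hence
$$[B_k,H]=\epsilon_kb_k+\frac{M^2}{2\sqrt N}\Big\{u_k\sum_{p+q=k}X_pY_q+u_k^{-1}(4\varrho_k+\pi_k+\pi_{-k}^*)\Big\}+O(u_kM^2\delta).$$
Here $X_p=u_p^{-1}(b_p+b_{-p}^*)$ and $Y_q=u_q(b_q-b_{-q}^*)$.

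Label each pair so that $|q|\le|p|$; then $u_p\lesssim u_k$. The braces are a sum of products of two commuting factors $b_{\pm p}^\#b_{\pm q}^\#$, with coefficients $O(u_ku_q/u_p)$. Let the factor with index $\pm p$ act as an annihilator. Both vectors satisfy
$$\sum_{\rm low}u_p^{-2}\|b_p\Psi\|^2\lesssim1,\qquad\sum_{\rm low}u_q^2\|b_q^\#\Psi\|^2\lesssim M^3 .$$
So the braces have matrix element $O(u_kM^{3/2})$. Together with the first claim, this proves the second. $\square$

## 9. Proof of Theorem 1(b)

Let $\mathsf H=H_1-\inf\operatorname{spec}H_1$. Let $G_t=e^{-t\mathsf H}$ on $\mathcal X_1$, extended by zero to $\mathcal F_+$. This operator is compact. Fix $M^{-2}\le t\le1$. For $k\in I$ put
$$\theta_k=e^{-t\epsilon_k},\qquad\mathsf E_k=b_kG_t-\theta_kG_tb_k .$$

**Step 1: approximate intertwining.** For unit vectors $\Phi_1,\Phi_2$, differentiate
$$e^{-(t-t')\epsilon_k}\langle G_{t-t'}\Phi_1,B_kG_{t'}\Phi_2\rangle$$
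with respect to $t'\in(0,t)$.

One of $t'$ and $t-t'$ is at least $t/2$, and $t\Gamma\gtrsim N^\varepsilon$. By Lemma 8, the corresponding vector lies in $\{\mathcal W_1\le\bar n/2\}$, up to a negligible error in the form norm. The other vector has form norm at most $N^C\min\{t',t-t'\}^{-1/2}$. Both $H$ and $B_k^\#$ change $\mathcal W_1$ by at most $2$. So the projections onto $\mathcal X_1$ may be removed from the derivative, with a negligible integrated error.

Now apply Proposition 9 and the bound $\|G_{t'}\Phi_i\|_*\lesssim1+(M^2t')^{-1/2}$, and integrate over $t'$. The first estimate of Proposition 9 lets us replace $B_k$ by $b_k$ at the endpoints. Since $\min\{t,1/\epsilon_k\}\gtrsim M^{-2}$, we obtain
$$\|\mathsf E_k\|\lesssim u_kM^2\delta\min\{t,1/\epsilon_k\}\lesssim(1-\theta_k)\,\delta\,(M/|k|)^{3/2}.$$
Therefore
$$\xi^2:=\sum_{k\in I}\frac{\|\mathsf E_k\|^2}{(1-\theta_k)^2}\lesssim\delta^2M^3L=\zeta^2L . \tag{9.1}$$

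**Step 2: the intertwining relations determine $G_t$.** Factor $\mathcal F_+=\mathcal F_I\otimes\mathcal F_{I^c}$. Let $P_0$ project onto the $b$-vacuum of the first factor. Regard $G'=P_0G_tP_0$ as an operator on $\mathcal F_{I^c}$, and put
$$\mathbb H_I=\sum_{k\in I}\epsilon_kb_k^*b_k,\qquad D=G_t-e^{-t\mathbb H_I}\otimes G' .$$
Then $D$ is compact and self-adjoint, $P_0DP_0=0$, and $b_kD-\theta_kDb_k=\mathsf E_k$.

If $D\ne0$, take a unit eigenvector $D\phi=d\phi$ with $|d|=\|D\|$. It lies in $\operatorname{Ran}D$, hence in the domain of each $b_k$, and it satisfies $(d-\theta_kD)b_k\phi=\mathsf E_k\phi$. Thus
$$\|b_k\phi\|\le\frac{\|\mathsf E_k\|}{|d|(1-\theta_k)}.$$
Since $1-P_0\le\sum_Ib_k^*b_k$, we get $\|(1-P_0)\phi\|\le\xi/|d|$. Consequently
$$\|D\|=|\langle\phi,D\phi\rangle-\langle P_0\phi,DP_0\phi\rangle|\le2|d|\,\|(1-P_0)\phi\|\le2\xi . \tag{9.2}$$

**Step 3: the other modes.** By (9.2), $1-2\xi\le\|G'\|\le1$. A unit vector $\phi\in\operatorname{Ran}P_0$ orthogonal to $\Omega$ lies in $\{\mathbb D\ge M^2/2\}$. By Propositions 6 and 7,
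$$\langle\phi,G_t\phi\rangle\le2M^{-2}\|\mathbb D^{1/2}G_{t/2}\|^2\lesssim M^{-2}(t^{-1}+L\mathfrak e).$$
If $t^{-1}\le2c_1M^2$ with $c_1$ small, the second eigenvalue of $G'$ is therefore at most $1/10$. For such $t$, every $\nu_j$ involving a mode outside $I$ also satisfies $e^{-t\nu_j}\le1/10$.

For $k\in I$, $\epsilon_k$ is exactly the Bogoliubov dispersion. So (9.2), the min–max principle and Lemma 8 give
$$\big|\max\{e^{-t\lambda_j},\tfrac1{10}\}-\max\{e^{-t\nu_j},\tfrac1{10}\}\big|\lesssim\zeta\sqrt L\qquad\text{for all }j.$$
For $j\ge1$ choose $t^{-1}=\min\{\nu_j,2c_1M^2\}$. If $\nu_j\le2c_1M^2$, we obtain $|\lambda_j-\nu_j|\lesssim\zeta\sqrt L\,\nu_j$. Otherwise we obtain $\lambda_j>c_1M^2$. Taking $\varepsilon$ small proves (b). $\square$

We record one more consequence. The ground state $\Psi_0$ of $H_1$ satisfies $(1-\theta_kG_t)b_k\Psi_0=\mathsf E_k\Psi_0$, so $\sum_I\|b_k\Psi_0\|^2\le\xi^2$. It also satisfies $\mathbb D\lesssim L\mathfrak e$, so $\sum_{k\notin I}\|b_k\Psi_0\|^2\lesssim L\eta^2$. With a suitable phase,
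$$\|\Psi_0-\Omega\|\lesssim\zeta\sqrt L. \tag{9.3}$$

## 10. Proof of Theorem 1(a)

Let $\Psi$ be either $\Psi_0$ or the trial state. In both cases $\mathbb D\lesssim L\mathfrak e$, $\mathfrak r\lesssim\mathfrak e$ and $\|\Psi-\Omega\|\le N^{-c}$.

Let $\Omega'=1(\mathcal N\le\bar n)\Omega$; this cutoff has a negligible effect. By (3.5), the form $\mathfrak r$ is $O(\mathfrak e)$ on $\Omega'$ and $O(N^{-c}\mathfrak e)$ on $\Psi-\Omega'$. Since $\pm\mathcal Y\lesssim L\mathfrak r$ on $\mathcal X_2$, we may replace $\langle\mathcal Y\rangle$ by its vacuum value. So (5.1) becomes
$$\langle H\rangle=E^{\rm Bog}+\mathcal E+\langle\Omega,\mathcal Y\Omega\rangle+O(\sqrt L\,\mathfrak e). \tag{10.1}$$

**Lower bound on $\mathcal E$.** Let $\sum'$ denote summation over triples with all three momenta in $(M,1/\ell]$. Put $\xi_p=\frac12\sum'_{q,r}\mathsf h_pb_q^*b_r^*\Omega$. By (6.1) and the summation rule,
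$$\sum p^2\|\xi_p\|^2=W+O(\mathfrak e),\qquad\sum\|\xi_p\|^2\lesssim\eta^2,\qquad\sum p^2b_p^*\xi_p=0 .$$
We use
$$\mathcal E\ge\mathcal U\ge2\operatorname{Re}\sum p^2\langle\xi_p,(\alpha_pb_p+R_p)\Psi\rangle-\sum p^2\|\xi_p\|^2.$$
In the $b_p$ term only $\alpha_p-1=O(M^2/p^2)$ survives, so that term is $O(\sqrt L\,\mathfrak e)$.

The $R_p$ term equals $\sum_k\langle\chi_kb_{-k}^*\Omega+\xi_k',\Pi_k'\Psi\rangle$, where
$$\chi_k=\sum\nolimits'_{p+q=k}p^2\omega_{pq}\gamma_q\mathsf h_p,\qquad\xi_k'=\sum_{p+q=k}p^2\omega_{pq}\sigma_qb_{-q}^*\xi_p .$$
These satisfy $|\chi_k|\lesssim\sqrt N\ell^2M^2/|k|$ and $\sum\|\xi'_k\|^2\lesssim\ell^2M^3\eta^2$. Three contributions are $O(\mathfrak e)$:

- that of $\xi_k'$, by (4.2);
- that of $\chi_k$ against $\Pi_k''$, by (4.5) and $\sum\chi_k^2\lesssim\ell^2M^6$;
- that of $\chi_k$ against $2\sqrt N\gamma_kb_k$, which is at most $C\big(N\langle\mathbb D\rangle\sum\chi_k^2/d_k\big)^{1/2}\lesssim L\sqrt{\ell M}\,\mathfrak e$.

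What remains is $\langle\Omega,\Psi\rangle\sum'p^2\gamma_q\mathsf f_r\mathsf h_p$. The summation rule removes $\gamma_q$. Symmetry in $q,r$ and the last identity in (6.1) give
$$\sum\nolimits'p^2\mathsf f_r\mathsf h_p=\tfrac12\sum\nolimits'p^2(\mathsf h_p-F)\mathsf h_p=W+O(\mathfrak e).$$
Hence $\mathcal E\ge W-C\sqrt L\,\mathfrak e$. Combining this with Proposition 7, Lemma 8 and (10.1), we find
$$E_N=E^{\rm Bog}+W+\langle\Omega,\mathcal Y\Omega\rangle+O(\sqrt L\,\mathfrak e). \tag{10.2}$$

**Evaluation.** Apply Wick's theorem to the quartic part of $\mathcal Y$. The pairing $q=r$ gives $O(N\ell^2M^{-2}\|\sigma\|_2^4)=O(\mathfrak e)$. The pairing $p+q+r=0$ gives $-\sum p^2\mathsf f_q\mathsf f_r+O(\mathfrak e)$, by the summation rule.

The definition of $F$ gives $W-\sum p^2\mathsf f_q\mathsf f_r=\sum p^2\mathsf f_r^2-\frac16\sum SF^2$. With $t'_{pq}=(p^2+q^2)\omega_{pq}$, this equals
$$2N\sum t_{pq}'^{\,2}\sigma_r^2\Big(\frac1{p^2+q^2}-\frac1S\Big)-4N\sum\frac{t'_{qr}t'_{pr}\sigma_p\sigma_q}S .$$
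The summation rule applies to both sums. At a cost $O(\mathfrak e)$, we may restrict to $\sum'$, replace $t'$ by $g$ and $\sigma_p$ by $-M^2/2p^2$, and pass to integrals. At the same cost, we may then restrict only one momentum to $(M,1/\ell]$.

The inner integrals are, with $q=-p-r$ in the first,
$$\int\frac{dp}{(2\pi)^3}\Big(\frac1{p^2+q^2}-\frac1S\Big)=\frac{(\sqrt3-1)|r|}{16\pi},$$
$$\int\frac{dq}{(2\pi)^3}\frac1{q^2S}=\frac1{8\pi^2|p|}\int_{-1}^1\!dc\int_0^\infty\!\frac{dz}{1+cz+z^2}=\frac1{8\pi^2|p|}\int_{\pi/3}^{2\pi/3}2\vartheta\,d\vartheta=\frac1{24|p|}.$$
Here we substituted $c=2\cos\vartheta$.

Put $\Lambda=\log\frac1{\ell M}$, so that $\int_{M<|p|\le1/\ell}|p|^{-3}\frac{dp}{(2\pi)^3}=\Lambda/2\pi^2$. The quadratic part of $\mathcal Y$ has vacuum value $Ng^2M^4\Lambda/64\pi^3+O(\mathfrak e)$. Altogether,
$$W+\langle\Omega,\mathcal Y\Omega\rangle=\frac{Ng^2M^4\Lambda}{64\pi^3}\Big(1+(\sqrt3-1)-\frac{4\pi}3\Big)+O(\mathfrak e).$$
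Finally, $Ng^2M^4=(8\pi\mathfrak a)^4N^{4\kappa-1}$ and $\Lambda=(1-\frac{3\kappa}2)\log N+O(1)$. Inserting these into (10.2) proves (a). $\square$

The corollary follows from (a) and (b), since $\alpha_\kappa-\kappa/2=(1-4\kappa)/3$ for $\kappa\le1/4$.
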